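\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ri}{{\rm i}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Res}{{\rm Res}}
\newcommand{\vans}{v_{\rm ans}}

\begin{document}

\title{Solitons at the Bottom of the Spectrum and Failure of the Subcritical Liouville Theorem in Periodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
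\maketitle

\begin{abstract}
By a theorem of Gidas and Spruck, the equation $-\Delta v=v^p$ has no positive solution on $\R^d$ if $p$ lies below the Sobolev exponent. We show that this Liouville theorem fails in every periodic medium, except for those which a change of coordinates makes homogeneous. In particular, for $d\geq3$ and slightly subcritical $p$, the nonlinear Schr\"odinger equation with any non-constant periodic potential has a localized solution whose frequency is exactly the bottom of the spectrum. The Liouville theorem fails on the lattice $\Z^d$ as well. The proof is a Lyapunov-Schmidt reduction around a slowly varying envelope. It rests on the observation that, in harmonic coordinates, the first correction to the energy of an envelope is minus a square. The same observation proves the positive slope conjecture of Ilan and Weinstein for the quintic equation on the line and the cubic equation in the plane.
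\end{abstract}

\section{Introduction}\label{S:intro}

Standing waves $e^{-\ri Et}u(x)$ of the focusing Gross-Pitaevskii equation in a crystal solve
\begin{equation}\label{GP}
-\Delta u+V(x)u-|u|^{p-1}u=Eu,\qquad x\in\R^d,
\end{equation}
where $p>1$ and $V\in L^\infty(\R^d,\R)$ is periodic with respect to a lattice $\Lambda$ of full rank. We write $\cC$ for a periodicity cell and $\av{h}$ for the mean of a periodic function $h$. The spectrum of $-\Delta+V$ is a union of bands. To its minimum $E_*$ belongs a positive periodic Bloch wave $w\in C^1(\R^d)$, which we normalize by $\av{w^2}=1$.

Let $d\geq3$ and $p_S:=\frac{d+2}{d-2}$. If $1<p<p_S$ and $E$ lies in a spectral gap, including the gap $(-\infty,E_*)$, then \eqref{GP} has localized solutions, see the survey \cite{Pa}. Variational methods also reach the \emph{lower} end of a finite gap \cite{BD,WZ,Me}. They do not reach the \emph{upper} end of a gap, and at $E=E_*$ there is a well-known obstruction. For constant $V$ the equation becomes $-\Delta u=|u|^{p-1}u$, which has no positive solution for $1<p<p_S$ by the Liouville theorem of Gidas and Spruck \cite{GS}. Whether a non-constant potential can support a localized solution at $E=E_*$ has, to our knowledge, remained open.

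For $E=E_*$ and $u>0$ the substitution $u=wv$ brings \eqref{GP} to the form
\begin{equation}\label{LE}
\cL v:=-\nabla\cdot(a(x)\nabla v)=b(x)v^p,\qquad x\in\R^d,
\end{equation}
with $a=w^2I$ and $b=w^{p+1}$. We study \eqref{LE} for a general \emph{periodic medium} $(a,b)$, where $a$ is a positive definite periodic matrix and $b$ is a positive periodic function. By a solution we mean a continuous weak solution. For $1<p\leq\frac d{d-2}$ there are no positive solutions in any medium \cite{KLS}. The question is therefore whether the Liouville theorem survives in the range
\begin{equation}\label{range}
\tfrac{d}{d-2}<p<p_S .
\end{equation}
This paper shows that it does not, and identifies the exceptional media.

We first describe the solutions. Let $\Phi(x)=x+\chi(x)$ be the \emph{harmonic coordinates}, defined by $\cL\Phi_j=0$ with $\chi$ periodic and $\av\chi=0$. We set
\begin{equation}\label{gA}
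g_{jk}:=\nabla\Phi_j\cdot a\nabla\Phi_k,\qquad A:=\av g .
\end{equation}
After a division of \eqref{LE} by $\av b$ and a linear change of $x$, we may suppose that $A=I$ and $\av b=1$. For small wave vectors $k$, the lowest Bloch eigenvalue of $\cL$ is then $|k|^2+O(|k|^3)$, and the Bloch wave is $e^{\ri k\cdot\Phi(x)}+O(|k|^2)$, see \cite{CV}. A packet of such waves is the slowly varying envelope ansatz
\begin{equation}\label{ansatz}
\vans(x):=\eps^{\frac{d-2}2}U(\eps\Phi(x)),\qquad 0<\eps\ll1 .
\end{equation}
For $p=p_S$ the envelope equation is $-\Delta U=U^{p_S}$, and we take its solution
\[
U(z):=(d(d-2))^{\frac{d-2}4}(1+|z|^2)^{-\frac{d-2}2}.
\]
This equation is invariant under dilations, so it does not determine $\eps$. The scale is selected at the next order. Up to scaling, the residual of \eqref{ansatz} is
\[
R(y,z):=-\big(g(y)-b(y)I\big):\nabla^2U(z),\qquad y=x,\quad z=\eps\Phi(x).
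\]
It has zero mean in $y$, so that $\cL$ can be inverted on it in the variable $y$. Compensating for $R$ lowers the energy by $\eps^2\Theta$, where
\begin{equation}\label{Theta}
\Theta:=\frac12\int_{\R^d}\big\langle R(\cdot,z)\,\cL^{-1}R(\cdot,z)\big\rangle\dd z\ \geq0 .
\end{equation}
Lowering $p$ changes the energy by a constant plus $c_d(p_S-p)\log\eps$, where $c_d:=\frac{(d-2)^2}{4d}\int U^{p_S+1}$. The two effects balance at
\begin{equation}\label{eps}
\eps^2=\frac{c_d}{2\Theta}\,(p_S-p),
\end{equation}
provided that $\Theta\neq0$.

\begin{defn}\label{D:flat}
The medium $(a,b)$ is called \emph{flat} if $g=bA/\av b$ almost everywhere.
\end{defn}

A flat medium is a homogeneous medium written in curvilinear coordinates, see Lemma \ref{L:flat}. Our main result uses the regularity and normalization assumptions (A1)--(A3) of Sec. \ref{S:ass}.

\begin{thm}\label{T:main}
Let $d\geq3$ and assume (A1)--(A3).
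\begin{enumerate}[(i)]
\item If the medium is not flat, then $\Theta>0$, and there are $c,\eta_0>0$ such that for every $p\in(p_S-\eta_0,p_S)$ equation \eqref{LE} has a positive solution $v$ with
\[
\sup_{\R^d}\Big|\frac{v}{\vans}-1\Big|\leq c\,(p_S-p)^{1/4},
\]
where $\vans$ is given by \eqref{ansatz} and \eqref{eps}.
\item If the medium is flat, then \eqref{LE} has no positive solution for any $p\in(1,p_S)$.
\end{enumerate}
\end{thm}

No non-constant potential leads to a flat medium. This answers the question about \eqref{GP}.

\begin{thm}\label{T:GP}
Let $d\geq3$ and let $V$ be bounded, periodic and not constant. For all $p<p_S$ close enough to $p_S$, equation \eqref{GP} with $E=E_*$ has a positive solution $u$ which lies between two positive multiples of $(1+|x|)^{2-d}$. If $d\geq5$, then $u\in H^1(\R^d)$.
\end{thm}

The argument also applies on the integer lattice. There, positive solutions are known not to exist for $p\leq\frac d{d-2}$ \cite{GHS} and to exist for $p>p_S$ \cite{HL}. The range \eqref{range} is left open in these papers, and the analogy with $\R^d$ suggests non-existence.

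\begin{thm}\label{T:lattice}
Let $d\geq3$. For all $p<p_S$ close enough to $p_S$, the equation
\[
\sum_{|y-x|=1}\big(v(x)-v(y)\big)=v(x)^p,\qquad x\in\Z^d,
\]
has a positive solution which lies between two positive multiples of $(1+|x|)^{2-d}$.
\end{thm}

A similar degeneracy occurs for the mass-critical exponent $p=1+\frac4d$. For even $V$, Ilan and Weinstein \cite{IW} constructed a branch of solitons $u_E$ of \eqref{GP} which bifurcates from $E_*$. Its power $P(E):=\|u_E\|_{L^2}^2$ is constant to leading order, so the envelope equation does not decide stability. They conjectured that $P$ has a positive slope at $E_*$ for every non-constant potential. Positive slope is the Vakhitov-Kolokolov condition for instability. Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^p$ in $H^1(\R^d)$, let $A$ be the matrix \eqref{gA} for $a=w^2I$, and put $\zeta:=(\det A)^{1/2}\av{w^{p+1}}^{-d/2}$.

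\begin{thm}\label{T:slope}
Let $d\in\{1,2\}$ and $p=1+\frac4d$, and let $V$ be bounded, periodic, even and not constant. For $E<E_*$ close to $E_*$ there is a smooth branch $E\mapsto u_E\in H^1(\R^d)$ of even positive solutions of \eqref{GP} such that, with $\eps:=\sqrt{E_*-E}$,
\begin{equation}\label{branch}
\av{w^{p+1}}^{d/4}\eps^{-d/2}\,\frac{u_E}{w}\big(\eps^{-1}A^{1/2}\,\cdot\,\big)\to Q\quad\text{in }L^{p+1}(\R^d)\quad\text{as }\eps\to0 .
\end{equation}
Any family of real even $H^1$-solutions with this property coincides with $u_E$ for small $\eps$. Moreover,
\[
P(E)=\zeta\big(\|Q\|_{L^2}^2-4\Theta(Q)\eps^2\big)+O(\eps^{5/2}),\qquad P'(E)=4\zeta\,\Theta(Q)+O(\eps^{1/2}),
\]
where the constant $\Theta(Q)$, defined in \eqref{ThetaB}, is strictly positive.
\end{thm}

Some comments on the results and on the origin of the method follow.

\begin{remark}
Let $\mathfrak g$ be a smooth periodic Riemannian metric, and take $a=(\det\mathfrak g)^{1/2}\mathfrak g^{-1}$ and $b=(\det\mathfrak g)^{1/2}$. Then \eqref{LE} reads $-\Delta_{\mathfrak g}v=v^p$, and flatness of the medium means that $\mathfrak g$ is the pull-back of a constant metric under $\Phi$. Hence the Liouville theorem holds for all $p\in(1,p_S)$ on the universal cover of a Riemannian torus of dimension $d\geq3$ if and only if the torus is flat. The Riemannian theorem in \cite{GS} assumes non-negative Ricci curvature. On tori this sufficient condition is thus also necessary.
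\end{remark}

\begin{remark}
The number $\eta_0$ depends on the medium, and we do not determine the full set of admissible $p$ for a given medium. Every $p$ in \eqref{range} is admissible for some medium, see Lemma \ref{L:serrin}. So $\frac d{d-2}$ is the exact Liouville exponent for the class of all periodic media. We make no claim about the edges of finite gaps, where the analogue of \eqref{Theta} has no evident sign.
\end{remark}

\begin{remark}
We take the strategy of the proof from the work of Dohnal and Romani \cite{DR} on Maxwell equations, which builds on \cite{DPS,DU}; see \cite{BDDT} for a recent application of the same approach. The solution is split into three parts. The first is an envelope carried by the Bloch wave at the spectral edge. The second is a regular part, which solves a uniformly invertible linear problem. The third is a remainder, found by contraction. In \cite{DR} the regular part is an error term, and a symmetry removes the invariances of the envelope equation. No symmetry removes the dilations in our problem, and it is the energy of the regular part which breaks them. Since the nonlinearity in Theorem \ref{T:main} is not polynomial, we carry out the splitting in physical rather than in Bloch variables.
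\end{remark}

\begin{remark}
Composing a slow profile with harmonic coordinates is a device from numerical homogenization \cite{AB,OZ}. The sign of $\Theta$ is a nonlinear relative of the sign of the Burnett tensor, found in \cite{COV}. The finite-dimensional reduction around $U$ in weighted supremum norms follows the usual pattern for almost critical problems \cite{Re,BLR,dPFM}.
\end{remark}

Sec. \ref{S:lin} introduces the function spaces and the linear tools. Sec. \ref{S:ass} lists the assumptions and determines when $\Theta$ vanishes. Theorems \ref{T:main} and \ref{T:GP} are proved in Sec. \ref{S:proof}, and Theorems \ref{T:lattice} and \ref{T:slope} in Sec. \ref{S:other}. The Appendix treats flat media and exponents far from $p_S$.

\section{Function Spaces, Cell Problem and Linear Estimates}\label{S:lin}

We work in a slow variable, in which the medium has a small period $\delta\in(0,1]$ and the operator is $\cL_\delta:=-\nabla\cdot a(\cdot/\delta)\nabla$. Assumptions (A1)--(A3) of Sec. \ref{S:ass} are in force. Constants denoted by $C$ do not depend on $\delta$.

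\subsection{Function Spaces}

Let $\rho(x):=(1+|x|^2)^{1/2}$. For $d\geq3$ we denote by $X$ the space of continuous functions and by $Y$ the space of measurable functions on $\R^d$ for which, respectively,
\[
\|\varphi\|_X:=\|\rho^{d-2}\varphi\|_{L^\infty}\qquad\text{and}\qquad\|f\|_Y:=\|\rho^{d+1}f\|_{L^\infty}
\]
are finite. Solutions are sought in
\[
X_\delta:=\{\varphi\in X\cap H^1_{\rm loc}(\R^d)\,:\,\cL_\delta\varphi\in Y\},\qquad\|\varphi\|_\delta:=\|\cL_\delta\varphi\|_Y .
\]

\subsection{Cell Problem and Two-Scale Functions}

If $h$ is bounded and periodic with $\av h=0$, then $\cL\psi=h$ has a unique periodic solution $\psi=:\cL^{-1}h$ of zero mean. Both $\psi$ and $\Phi$ are of class $C^1$, see \cite[Sec. 8.11]{GT}. We have $\av{h\,\cL^{-1}h}=\av{\nabla\psi\cdot a\nabla\psi}>0$ unless $h=0$. Moreover, $\xi\cdot A\xi$ is the minimum of $\av{(\xi+\nabla\psi)\cdot a(\xi+\nabla\psi)}$ over all periodic $\psi$, so that $0<A\leq\av a$.

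A \emph{two-scale function} is a finite sum $F(y,z)=\sum_lh_l(y)F_l(z)$ with bounded periodic $h_l$ and smooth $F_l$. The mean $\av F$ and the operators $\cL$, $\cL^{-1}$ act on $y$. We put
\[
F^\delta(x):=F\big(x/\delta,\ \delta\Phi(x/\delta)\big).
\]
In particular, $h^\delta=h(\cdot/\delta)$ for a function of $y$ alone. Note that $\delta\Phi(x/\delta)=x+O(\delta)$ uniformly in $x$.

\begin{lem}\label{L:chain}
Suppose that $h_l\in C^1$ and $\cL h_l\in L^\infty$ for all $l$. Then
\[
\cL_\delta F^\delta=\big(\delta^{-2}\cL F+\delta^{-1}\cM F-g:\nabla_z^2F\big)^\delta,\qquad \cM F:=-2\sum_{k=1}^d(a\nabla\Phi_k)\cdot\nabla_y\partial_{z_k}F,
\]
and $\av{\cM F}=0$.
\end{lem}

\begin{proof}
The formula follows from the chain and product rules, because $\nabla\cdot(a\nabla\Phi_k)=0$. Testing this last equation with $h_l$ on the torus gives $\av{a\nabla\Phi_k\cdot\nabla h_l}=0$.
\end{proof}

\begin{lem}\label{L:avg}
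Suppose that $|\partial^\gamma F_l|\leq C\rho^{-d-1/2}$ for all $l$ and $|\gamma|\leq d+3$. Then
\[
\int_{\R^d}F^\delta\dd x=\int_{\R^d}\av{F(\cdot,z)}\dd z+O(\delta^4).
\]
\end{lem}

\begin{proof}
Since $\Phi(y+\ell)=\Phi(y)+\ell$ for $\ell\in\Lambda$, the left-hand side equals
\[
\sum_l\int_\cC h_l(y)\,\delta^d\sum_{\ell\in\Lambda}F_l\big(\delta\Phi(y)+\delta\ell\big)\dd y .
\]
The Fourier transform of $F_l$ is $O(|k|^{-d-3})$. Poisson's summation formula therefore yields
\begin{equation}\label{Poisson}
\delta^d|\cC|\sum_{\ell\in\Lambda}F_l(z+\delta\ell)=\int_{\R^d}F_l+O(\delta^{d+3})
\end{equation}
uniformly in $z$, and the claim follows.
\end{proof}

\subsection{Inhomogeneous Linear Equation}

\begin{lem}\label{L:green}
Let $d\geq3$.
\begin{enumerate}[(i)]
\item The map $\cL_\delta:X_\delta\to Y$ is bijective and $\|\varphi\|_X\leq C\|\varphi\|_\delta$. For $\varphi,\tilde\varphi\in X_\delta$ we have $\nabla\varphi\in L^2$ and $\int\tilde\varphi\,\cL_\delta\varphi=\int\nabla\tilde\varphi\cdot a^\delta\nabla\varphi$.
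\item If $\|\varphi_n\|_{\delta_n}$ is bounded, then a subsequence of $(\varphi_n)$ converges locally uniformly to some $\varphi\in X$. If in addition $\delta_n\to0$, then $\cL_{\delta_n}\varphi_n\to-\Delta\varphi$ in distributions along this subsequence.
\end{enumerate}
\end{lem}

\begin{proof}
\textit{(i)} By \cite{LSW}, the Green function of $\cL_\delta$ is bounded by $C|x-y|^{2-d}$, where $C$ depends only on $d$ and the ellipticity constants. Surjectivity and the estimate follow from
\begin{equation}\label{conv}
\int_{\R^d}|x-y|^{2-d}\rho(y)^{-d-s}\dd y\leq C_s\,\rho(x)^{2-d}\qquad(s>0).
\end{equation}
Injectivity follows from the maximum principle. Caccioppoli's inequality gives $\int_{t<|x|<2t}|\nabla\varphi|^2\leq Ct^{2-d}\|\varphi\|_\delta^2$ for $t\geq1$, which justifies the integration by parts.

\textit{(ii)} The sequence is bounded in $X$. It is locally equicontinuous by the De Giorgi-Nash estimate \cite[Theorem 8.24]{GT}, so a subsequence converges. Let $\tau\in C_c^\infty(\R^d)$ and $\delta=\delta_n\to0$. By Lemma \ref{L:chain},
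\[
\int\tau\,\cL_\delta\varphi_n=\int\tau^\delta\cL_\delta\varphi_n+O(\delta)=-\int\varphi_n\,(g:\nabla^2\tau)^\delta+O(\delta)\ \to\ -\int\varphi\,\Delta\tau,
\]
because $g^\delta$ converges weakly-$*$ to $A=I$.
\end{proof}

\section{Assumptions}\label{S:ass}

The medium is required to satisfy the following conditions.
\begin{enumerate}
\item[(A1)] The matrix $a$ is periodic, symmetric, positive definite and H\"older continuous.
\item[(A2)] The function $b$ is periodic, measurable, and bounded above and below by positive constants.
\item[(A3)] $A=I$ and $\av b=1$.
\end{enumerate}
Condition (A3) is only a normalization. Dividing \eqref{LE} by a constant and changing $x$ linearly transforms $g$ and $A$ in the same way, so it does not affect flatness.

In Theorem \ref{T:GP} the coefficient $w^{p+1}$ depends on $p$. We therefore prove Theorem \ref{T:main}(i) with $b$ replaced in \eqref{LE} by any periodic $b_p$ such that
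\begin{enumerate}
\item[(A4)] $\|b_p-b\|_{L^\infty}\leq C(p_S-p)$.
\end{enumerate}
Flatness and $\Theta$ still refer to $(a,b)$.

After rescaling, Theorems \ref{T:main} and \ref{T:slope} both concern the equation
\begin{equation}\label{scaled}
\cL_\delta\varphi+\lambda m^\delta\varphi=b_p^\delta\varphi^p,
\end{equation}
whose energy is
\[
I_\delta(\varphi):=\int_{\R^d}\Big(\frac12\nabla\varphi\cdot a^\delta\nabla\varphi+\frac\lambda2m^\delta\varphi^2-\frac{b_p^\delta}{p+1}\varphi^{p+1}\Big)\dd x .
\]
We consider it in two regimes. Each has a limit exponent $q$ and a family of envelopes $B$ solving $-\Delta B+\lambda B=B^q$.
\begin{enumerate}
\item[(I)] Here $d\geq3$, $\lambda=0$, $q=p_S$ and $p=p_S-\delta^2$. The envelope is $B=U_\theta:=\mu^{\frac{d-2}2}U(\mu(\cdot-\xi))$, where $\theta=(\mu,\xi)$ ranges over a compact subset of $(0,\infty)\times\R^d$.
\item[(II)] Here $d\in\{1,2\}$, $\lambda\in[\frac12,2]$, $p=q=1+\frac4d$ and $b_p=b$. The function $m$ satisfies (A2) and $\av m=1$. The envelope is $B=Q_\lambda:=\lambda^{d/4}Q(\sqrt\lambda\,\cdot)$.
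\end{enumerate}
All estimates below are uniform in $\theta$ and $\lambda$. We use two known non-degeneracy results.
\begin{enumerate}
\item[(N1)] The two lowest eigenvalues of $-\Delta f=\nu U_\theta^{p_S-1}f$ in $\dot H^1(\R^d)$ are $\nu=1$ and $\nu=p_S$. The eigenspace of the second one is spanned by the $d+1$ linearly independent functions $N_i:=\partial_{\theta_i}U_\theta$, see \cite{Re,BE}.
\item[(N2)] $Q$ is a Schwartz function, and the kernel of $-\Delta+1-pQ^{p-1}$ in $H^1(\R^d)$ is spanned by the odd functions $\partial_jQ$, see \cite{We,Kw}.
\end{enumerate}

In both regimes we define the two-scale function
\begin{equation}\label{R}
R:=-g:\nabla^2B+\lambda mB-bB^q=-(g-I):\nabla^2B+\lambda(m-1)B-(b-1)B^q .
\end{equation}
All coefficients in the second expression have zero mean. Hence we may set
\begin{equation}\label{ThetaB}
\Theta(B):=\frac12\int_{\R^d}\av{R\,\cL^{-1}R}\dd z .
\end{equation}
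For $B=U$ this is the constant $\Theta$ in \eqref{Theta}. A change of variables gives
\begin{equation}\label{Thetascale}
\Theta(U_\theta)=\mu^2\Theta,\qquad\Theta(Q_\lambda)=\lambda^2\Theta(Q).
\end{equation}

\begin{lem}\label{L:sign}
In regime (I), $\Theta>0$ unless the medium is flat. In regime (II), $\Theta(Q)>0$ unless $m=b$ almost everywhere.
\end{lem}

\begin{proof}
We have $\Theta(B)\geq0$, and equality forces $R(y,\cdot)\equiv0$ for almost every $y$. Fix such a $y$.

In regime (I), the symmetric matrix $D:=g(y)-b(y)I$ satisfies $D:\nabla^2U\equiv0$. We have $\nabla^2U(z)=\alpha(z)I+\beta(z)\,z\otimes z$ with nowhere vanishing $\alpha$ and $\beta$. Taking $z=0$ gives ${\rm tr}\,D=0$. Then $z\cdot Dz\equiv0$, so $D=0$.

In regime (II), we average $R(y,\cdot)=0$ over the orthogonal group. With $t:=\frac1d{\rm tr}\,g(y)$ this gives $(m(y)-t)Q=(b(y)-t)Q^p$. Since $Q$ and $Q^p$ are linearly independent, $m(y)=t=b(y)$.
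\end{proof}

\section{Proof of Theorems \ref{T:main} and \ref{T:GP}}\label{S:proof}

Part (ii) of Theorem \ref{T:main} is contained in Lemma \ref{L:flat}. For part (i), let the medium be non-flat, so that $\Theta>0$ by Lemma \ref{L:sign}. We set
\begin{equation}\label{rescale}
\delta:=\sqrt{p_S-p},\qquad v(x)=\delta^{\frac2{p-1}}\varphi(\delta x).
\end{equation}
Then \eqref{LE}, with $b_p$ in place of $b$, becomes \eqref{scaled} in regime (I). The parameters of the envelope range over
\[
\Sigma:=[\tfrac12\mu_*,2\mu_*]\times\{|\xi|\leq1\},\qquad\mu_*^2:=\frac{c_d}{2\Theta}.
\]
We take $\delta$ so small that $(d-2)p\geq d+\frac32$.

\subsection{Lyapunov-Schmidt Decomposition}

On the cell, the kernel of $\cL$ consists of the constants, which form the Bloch wave at the spectral edge. The projection of \eqref{scaled} onto this kernel gives the envelope equation at leading order. On the complement $\cL$ is invertible. Accordingly, we write
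\begin{equation}\label{W}
\varphi=W+r,\qquad W:=B^\delta+Z,\qquad Z:=(\delta^2\psi+\delta^3\omega)^\delta,
\end{equation}
where $\psi$ and $\omega$ are two-scale functions of zero mean. The unknowns are determined in three steps.
\begin{enumerate}[(1)]
\item For a given envelope $B$, the regular part $Z$ is obtained from two linear cell problems.
\item For given $\theta\in\Sigma$, a contraction argument gives $r$ such that \eqref{scaled} holds up to $d+1$ Lagrange multipliers.
\item The multipliers vanish when $\theta$ maximizes the reduced energy.
\end{enumerate}

\subsection{Component $Z$}

We carry out this step in both regimes. With $R$ as in \eqref{R}, we define
\[
\psi:=-\cL^{-1}R,\qquad\omega:=-\cL^{-1}\cM\psi .
\]
The second definition is admissible because $\av{\cM\psi}=0$. Let
\[
\Res:=\cL_\delta W+\lambda m^\delta W-b_p^\delta W^p .
\]

\begin{lem}\label{L:ansatz}
In both regimes and for small $\delta$ we have $|\Res|\leq C\delta^2\rho^{-d-1}$ and
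\begin{equation}\label{energy}
I_\delta(W)=\int_{\R^d}\Big(\frac12|\nabla B|^2+\frac\lambda2B^2-\frac{\av{b_p}}{p+1}B^{p+1}\Big)\dd z-\delta^2\Theta(B)+O(\delta^3).
\end{equation}
In regime (I), the map $\theta\mapsto W\in X_\delta$ is of class $C^1$, and
\begin{equation}\label{Wclose}
\|W-U_\theta\|_X+\|\partial_{\theta_i}W-N_i\|_X\leq C\delta .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1.} \textit{The residual.} Lemma \ref{L:chain} and the choice of $\psi$ and $\omega$ give
\begin{equation}\label{ids}
\cL_\delta B^\delta=(R-\lambda mB+bB^q)^\delta,\qquad\cL_\delta Z=-R^\delta+\delta^2T^\delta,
\end{equation}
where $T:=\cM\omega-g:\nabla_z^2(\psi+\delta\omega)$. In regime (II) all these functions decay rapidly in $z$. In regime (I) we have $|\partial^\gamma B|\leq C_\gamma\rho^{2-d-|\gamma|}$. Thus, in both regimes,
\[
|R|+|\psi|+|\nabla_y\psi|\leq C\rho(z)^{-d},\qquad|\omega|+|\nabla_y\omega|\leq C\rho(z)^{-d-1},\qquad|T|\leq C\rho(z)^{-d-2}.
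\]
In regime (I) the same bounds hold for the $\theta$-derivatives of any order. Since $\cL_\delta W=(bB^q+\delta^2T)^\delta$ there, the last assertion of the lemma follows. In particular, $W$ is then comparable with $\rho^{2-d}$.

Next we claim that
\begin{equation}\label{nl}
\big|(b_pB^p-bB^q)^\delta\big|+\big|W^p-(B^\delta)^p\big|+\lambda|Z|\leq C\delta^2\rho^{-d-1}.
\end{equation}
In regime (II) this is clear. In regime (I) it follows from (A4), from $W=B^\delta(1+O(\delta^2))$, and from
\[
|B^p-B^q|\leq C\delta^2B^p(1+|\log B|),\qquad B^p\leq C\rho^{-d-3/2}.
\]
By \eqref{ids} we have $\Res=\delta^2T^\delta+\lambda m^\delta Z+(bB^q)^\delta-b_p^\delta W^p$, so \eqref{nl} gives the bound on $\Res$.

\textbf{Step 2.} \textit{The energy of $B^\delta$.} By the chain rule, $\nabla B^\delta\cdot a^\delta\nabla B^\delta=(\nabla B\cdot g\nabla B)^\delta$. Hence the integrand of $I_\delta(B^\delta)$ is $F^\delta$ for a two-scale function $F$. Since $\av g=I$, Lemma \ref{L:avg} shows that $I_\delta(B^\delta)$ equals the integral in \eqref{energy} up to $O(\delta^4)$. This is the advantage of harmonic coordinates: there is no term of order $\delta^2$ at this stage.

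\textbf{Step 3.} \textit{The contribution of $Z$.} We expand $I_\delta$ at $B^\delta$ and integrate by parts. Since $|Z|\leq C\delta^2\rho^{-d}$, the terms without derivatives that are of second or higher order in $Z$ contribute $O(\delta^4)$. Using \eqref{ids} and \eqref{nl}, we get
\begin{align*}
I_\delta(W)-I_\delta(B^\delta)&=\int R^\delta Z+\frac12\int Z\,\cL_\delta Z+O(\delta^4)\\
&=\frac12\int R^\delta Z+O(\delta^4)=\frac{\delta^2}2\int(R\psi)^\delta+O(\delta^3).
\end{align*}
By Lemma \ref{L:avg} and \eqref{ThetaB}, the right-hand side is $-\delta^2\Theta(B)+O(\delta^3)$.
\end{proof}

\subsection{Component $r$}\label{S:r}

For the rest of this section we are in regime (I) with $\theta\in\Sigma$. Put
\[
K_i:=U_\theta^{p_S-1}N_i,\qquad\cV:=p\,b_p^\delta W^{p-1}.
\]
Then $|K_i|+|\partial_\theta K_i|\leq C\rho^{-d-2}$ and $0\leq\cV\leq C\rho^{-7/2}$. The Gram matrix $\Gamma_{ij}:=\int K_iN_j$ is positive definite, uniformly on $\Sigma$.

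\begin{lem}\label{L:lin}
For small $\delta$ and every $f\in Y$, the problem
\[
\cL_\delta r-\cV r=f+\sum_ic_iK_i,\qquad\int K_ir=0\quad\text{for all }i,
\]
has a unique solution $(r,c)\in X_\delta\times\R^{d+1}$, and $\|r\|_\delta+|c|\leq C\|f\|_Y$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{tail}
\rho^{d+1}|\cV r|\leq C\rho^{-1/2}\,\rho^{d-2}|r| .
\end{equation}
Together with Lemma \ref{L:green}, this shows that multiplication by $\cV$ is compact from $X_\delta$ to $Y$. So the problem is Fredholm of index zero, and it suffices to prove the estimate.

If the estimate fails, there are $\delta_n\to0$, $\theta_n\to\theta$, $f_n\to0$ in $Y$, and solutions with $\|r_n\|_{\delta_n}+|c^{(n)}|=1$. Along a subsequence, $c^{(n)}\to c$ and $r_n\to r\in X$ locally uniformly. Note that $b_p^\delta$ converges weakly-$*$ to $1$. By Lemma \ref{L:green}(ii), \eqref{Wclose} and dominated convergence,
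\[
-\Delta r-p_SU_\theta^{p_S-1}r=\sum_ic_iK_i,\qquad\int K_ir=0\quad\text{for all }i.
\]
Lemma \ref{L:green}(i) with $a=I$ shows that $r\in\dot H^1$ and allows us to test this equation with $N_j$. We obtain $\Gamma c=0$, hence $c=0$. By (N1), $r$ is a linear combination of the $N_i$, and the constraints give $r=0$. Now \eqref{tail} implies $\cV r_n\to0$ in $Y$. The equation for $r_n$ then yields $\|r_n\|_{\delta_n}\to0$, a contradiction.
\end{proof}

\begin{lem}\label{L:nonlin}
There is $r_0>0$ such that, for small $\delta$ and all $\theta\in\Sigma$, the problem
\begin{equation}\label{proj}
\cL_\delta(W+r)-b_p^\delta(W+r)^p=\sum_ic_iK_i,\qquad\int K_ir=0\quad\text{for all }i,
\end{equation}
has exactly one solution $(r,c)$ with $\|r\|_\delta\leq r_0$. It satisfies $\|r\|_\delta\leq C\delta^2$ and $W+r\geq W/2>0$, and it is of class $C^1$ in $\theta$.
\end{lem}

\begin{proof}
For small $r_0$, the bound $\|r\|_\delta\leq r_0$ implies $|r|\leq W/2$. Problem \eqref{proj} is the problem of Lemma \ref{L:lin} with
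\[
f=-\Res+\cN(r),\qquad\cN(r):=b_p^\delta\big((W+r)^p-W^p-pW^{p-1}r\big).
\]
Since $W^p\leq C\rho^{-d-1}$, the map $\cN$ is smooth from this ball to $Y$, and
\[
\|\cN(r)-\cN(\tilde r)\|_Y\leq C\big(\|r\|_\delta+\|\tilde r\|_\delta\big)\|r-\tilde r\|_\delta .
\]
Moreover, $\|\Res\|_Y\leq C\delta^2$. After decreasing $r_0$, Banach's fixed point theorem gives existence, uniqueness and the estimate. The linearization of \eqref{proj} at the solution is Fredholm of index zero. It is injective, because it differs from the operator in Lemma \ref{L:lin} by $O(\delta^2)$. The implicit function theorem gives the $C^1$-dependence.
\end{proof}

\subsection{Parameters $\mu$ and $\xi$}\label{S:param}

We define the reduced energy $J(\theta):=I_\delta(W+r)$, which is of class $C^1$ on $\Sigma$. By Taylor's formula,
\[
J(\theta)=I_\delta(W)+\int\Res\cdot r+O(\|r\|_\delta^2)=I_\delta(W)+O(\delta^4).
\]
In \eqref{energy}, the integral $\int|\nabla U_\theta|^2$ is independent of $\theta$, while
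\[
\int U_\theta^{p+1}=\mu^{-\delta^2(d-2)/2}\int U^{p+1}.
\]
We expand the power of $\mu$ and use $\av{b_p}=1+O(\delta^2)$, $\frac{d-2}{2(p_S+1)}=\frac{(d-2)^2}{4d}$ and \eqref{Thetascale}. The result is
\begin{equation}\label{J}
J(\mu,\xi)=J_0(\delta)+\delta^2\big(c_d\log\mu-\Theta\mu^2\big)+O(\delta^3),
\end{equation}
where $J_0(\delta)$ does not depend on $\theta$.

The dependence on $\xi$ is not visible in \eqref{J}, but periodicity suffices. Suppose that $\xi$ and $\xi+\delta\ell$, with $\ell\in\Lambda$, both lie in the closed unit ball. Replacing $\xi$ by $\xi+\delta\ell$ translates $W$ and $K_i$ by $\delta\ell$ and leaves the coefficients unchanged. The translate of $r$ solves the new problem \eqref{proj}, and its norm is still $O(\delta^2)$. Uniqueness gives $J(\mu,\xi+\delta\ell)=J(\mu,\xi)$.

Hence $J$ attains its maximum over $\Sigma$ at a point with $|\xi|\leq C\delta$. The bracket in \eqref{J} is strictly concave and has a non-degenerate maximum at $\mu_*$. The maximizer therefore satisfies
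\begin{equation}\label{theta}
|\mu-\mu_*|\leq C\delta^{1/2},\qquad|\xi|\leq C\delta .
\end{equation}
It is an interior point of $\Sigma$, and so $\nabla J=0$ there. Differentiating the constraint in \eqref{proj} gives $\int K_i\,\partial_{\theta_j}r=-\int r\,\partial_{\theta_j}K_i=O(\delta^2)$. With \eqref{Wclose} we obtain
\[
0=\partial_{\theta_j}J=\sum_ic_i\int K_i\,\partial_{\theta_j}(W+r)=\sum_ic_i\big(\Gamma_{ij}+O(\delta)\big)\qquad\text{for all }j.
\]
Thus $c=0$ for small $\delta$, and $\varphi=W+r$ is a positive solution of \eqref{scaled}.

\subsection{Approximation Error of $\vans$}

By \eqref{Wclose}, Lemma \ref{L:nonlin} and \eqref{theta}, we have $\varphi=U_{(\mu_*,0)}^\delta\,(1+O(\delta^{1/2}))$ uniformly on $\R^d$. Moreover, $\delta^{2/(p-1)}=\delta^{(d-2)/2}(1+O(\delta^2|\log\delta|))$. Going back through \eqref{rescale}, we find
\[
v(x)=(\mu_*\delta)^{\frac{d-2}2}U\big(\mu_*\delta\,\Phi(x)\big)\big(1+O(\delta^{1/2})\big).
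\]
Since $\mu_*\delta$ is the number $\eps$ in \eqref{eps}, Theorem \ref{T:main} is proved. \qed

\medskip
For Theorem \ref{T:GP} we take $a=w^2I$, $b=w^{p_S+1}$ and $b_p=w^{p+1}$. Conditions (A1), (A2) and (A4) hold, and the medium is not flat by Lemma \ref{L:GPflat}. After the normalization (A3) we obtain a solution $v$ as above, and $u=wv$ solves \eqref{GP} with $E=E_*$. It is comparable with $\rho^{2-d}$. If $d\geq5$, then $v\in L^2$. Since also $\nabla v\in L^2$ by Lemma \ref{L:green}, we get $u\in H^1$. \qed

\section{Proof of Theorems \ref{T:lattice} and \ref{T:slope}}\label{S:other}

\subsection{The Lattice $\Z^d$}

We rescale as in \eqref{rescale}. Now $\varphi$ is defined on $\delta\Z^d$, integrals are replaced by the sums $\delta^d\sum_{x\in\delta\Z^d}$, and $b_p=1$. The operator and the energy are
\[
\cL_\delta\varphi(x):=\delta^{-2}\sum_{j=1}^d\big(2\varphi(x)-\varphi(x+\delta e_j)-\varphi(x-\delta e_j)\big),\qquad I_\delta(\varphi):=\delta^d\sum\Big(\frac12\varphi\,\cL_\delta\varphi-\frac{\varphi^{p+1}}{p+1}\Big).
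\]
Sec. \ref{S:r} and \ref{S:param} use only the periodicity, the symmetry of $\cL_\delta$ on $X_\delta$, and the estimates and convergence statements of Lemmas \ref{L:green} and \ref{L:ansatz}. We check these.

The Green function $G$ of $\cL_1$ on $\Z^d$ is even and satisfies $G(x)=c|x|^{2-d}+O(|x|^{-d})$ as $|x|\to\infty$, see \cite[Theorem 4.3.1]{LL}. Hence $|G(x)|\leq C\rho(x)^{2-d}$ and $|G(x+e_j)-G(x)|\leq C\rho(x)^{1-d}$. By the maximum principle, every $\varphi\in X_\delta$ satisfies $\varphi(x)=\delta^2\sum_yG(\frac{x-y}\delta)\cL_\delta\varphi(y)$. This shows that $\cL_\delta:X_\delta\to Y$ is bijective and symmetric, and that
\[
\|\varphi\|_X\leq C\|\varphi\|_\delta,\qquad|\varphi(x+\delta e_j)-\varphi(x)|\leq C\delta\|\varphi\|_\delta .
\]
So the compactness in Lemma \ref{L:green}(ii) holds for the multilinear interpolations. The limit of $\cL_{\delta_n}\varphi_n$ is identified by summation by parts.

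As $W$ we take the restriction of $U_\theta$ to $\delta\Z^d$, so \eqref{Wclose} is trivial. By Taylor's formula,
\[
\cL_\delta W=U_\theta^{p_S}-\frac{\delta^2}{12}\sum_j\partial_j^4U_\theta+O(\delta^4\rho^{-d-4}).
\]
Together with the bound on $|B^p-B^q|$ used for \eqref{nl}, this gives $\|\Res\|_Y\leq C\delta^2$. We insert the expansion into $I_\delta(W)$ and replace sums by integrals using \eqref{Poisson}. This gives \eqref{energy} with $\Theta(U_\theta)=\mu^2\Theta$, where now
\[
\Theta:=\frac1{24}\sum_{j=1}^d\int_{\R^d}(\partial_j^2U)^2\dd z>0 .
\]
With this value of $\Theta$, Sec. \ref{S:r} and \ref{S:param} yield a solution comparable with $\rho^{2-d}$. Theorem \ref{T:lattice} follows. \qed

\subsection{The Mass-Critical Equation}

For $\lambda\in[\frac12,2]$ we substitute
\begin{equation}\label{subst}
E=E_*-\lambda\delta^2,\qquad u(x)=\av{w^{p+1}}^{-d/4}\delta^{d/2}\,w(x)\,\varphi(\delta A^{-1/2}x).
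\end{equation}
For real $u$, equation \eqref{GP} becomes \eqref{scaled} in regime (II). The coefficients are $a=w^2A^{-1}$, $m=w^2$ and $b=w^{p+1}/\av{w^{p+1}}$, all evaluated at $A^{1/2}y$. They satisfy (A1)--(A3), and
\begin{equation}\label{mass}
\|u\|_{L^2}^2=\zeta\int m^\delta\varphi^2 .
\end{equation}
Since $V$ is not constant, neither is $w$. Hence $m\neq b$, and $\Theta(Q)>0$ by Lemma \ref{L:sign}.

As $V$ is even, the functions $w$ and $g$ are even and $\Phi$ is odd. It follows that $W$ in \eqref{W} is even. We work in the even subspaces of $H^1$ and $H^{-1}$, which removes the translations. The function $W$ is bounded in $H^1$, and $|W-Q_\lambda|\leq C\delta\rho^{-2}$.

\textbf{Step 1.} \textit{The operator $L:=\cL_\delta+\lambda m^\delta-pb^\delta W^{p-1}:H^1\to H^{-1}$ has a uniformly bounded inverse on even functions.} Since $L$ is symmetric, it suffices to bound it from below. Suppose that $\delta_n\to0$, $\lambda_n\to\lambda$, and that $r_n$ are even with $\|r_n\|_{H^1}=1$ and $Lr_n\to0$ in $H^{-1}$. Along a subsequence, $r_n\to r$ weakly in $H^1$ and strongly in $L^2_{\rm loc}$. We test with $\tau^\delta$ for $\tau\in C_c^\infty$; these functions are bounded in $H^1$. As in Lemma \ref{L:green}(ii), we obtain $(-\Delta+\lambda-pQ_\lambda^{p-1})r=0$. By (N2), $r=0$. Thus $\int W^{p-1}r_n^2\to0$, and testing with $r_n$ gives $\|r_n\|_{H^1}\to0$, a contradiction.

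\textbf{Step 2.} \textit{The branch.} By Lemma \ref{L:ansatz}, $\|\Res\|_{H^{-1}}\leq C\delta^2$. The nonlinearity is a continuous polynomial map from $H^1$ to $H^{-1}$. Banach's fixed point theorem gives an even solution $\varphi_\lambda=W+r$ with $\|r\|_{H^1}\leq C\delta^2$. It is the only even solution in a ball around $W$ whose radius does not depend on $\delta$.

Let $\tilde\varphi$ be any even $H^1$-solution for which $\|\tilde\varphi-Q_\lambda\|_{L^{p+1}}$ is small. Testing the difference of the two equations with $\tilde\varphi-\varphi_\lambda$ gives $\|\tilde\varphi-\varphi_\lambda\|_{H^1}\leq C\|\tilde\varphi-\varphi_\lambda\|_{L^{p+1}}$. Hence $\tilde\varphi=\varphi_\lambda$. This characterization shows that the function $u_E$ given by \eqref{subst} depends only on the product $\lambda\delta^2$. It also proves \eqref{branch} and the uniqueness statement.

The negative part $\varphi^-$ of $\varphi_\lambda$ is small in $L^{p+1}$, since $Q_\lambda>0$. Testing the equation with $\varphi^-$ gives $\|\varphi^-\|_{L^{p+1}}^2\leq C\|\varphi^-\|_{L^{p+1}}^{p+1}$. So $\varphi^-=0$, and $\varphi_\lambda>0$ by the strong maximum principle.

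The linearization at $\varphi_\lambda$ differs from $L$ by $O(\delta^2)$, so it has a uniformly bounded inverse as well. Hence $\varphi_\lambda$ is smooth in $\lambda$. Differentiating \eqref{scaled} repeatedly shows that each derivative $\partial_\lambda^k\varphi_\lambda$ is bounded in $H^1$ uniformly in $\delta$.

\textbf{Step 3.} \textit{The slope.} Let $S(\lambda):=I_\delta(\varphi_\lambda)$. Since $\varphi_\lambda$ is a critical point, $S'(\lambda)=\frac12\int m^\delta\varphi_\lambda^2$. By \eqref{subst} and \eqref{mass},
\begin{equation}\label{PS}
P(E)=2\zeta S'(\lambda),\qquad P'(E)=-2\zeta\delta^{-2}S''(\lambda).
\end{equation}
Taylor's formula gives $S(\lambda)=I_\delta(W)+O(\delta^4)$. By Pohozaev's identity $\frac12\int|\nabla Q_\lambda|^2=\frac1{p+1}\int Q_\lambda^{p+1}$, the integral in \eqref{energy} equals $\frac\lambda2\|Q\|_{L^2}^2$. Hence the function
\[
e(\lambda):=S(\lambda)-\frac\lambda2\|Q\|_{L^2}^2+\delta^2\lambda^2\Theta(Q)
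\]
satisfies $\|e\|_{C^0}\leq C\delta^3$ on $[\frac12,2]$. By Step 2, $\|e\|_{C^{12}}\leq C$. The interpolation inequality $\|e\|_{C^2}\leq C\|e\|_{C^0}^{5/6}\|e\|_{C^{12}}^{1/6}$ yields $\|e\|_{C^2}\leq C\delta^{5/2}$. Inserting this into \eqref{PS} at $\lambda=1$ and $\delta=\eps$ gives both expansions in Theorem \ref{T:slope}. \qed

\appendix
\section{Appendix}

\subsection{Flat Media}

\begin{lem}\label{L:flat}
Assume (A1) and (A2), and let the medium be flat. Then $\Phi$ is a $C^1$-diffeomorphism of $\R^d$ and $\av{|\det D\Phi|}=1$. Under (A3), a positive function $v$ solves \eqref{LE} if and only if $\hat v:=v\circ\Phi^{-1}$ solves $-\Delta\hat v=\hat v^p$. In particular, for $d\geq3$ there is no positive solution with $1<p<p_S$.
\end{lem}

\begin{proof}
The continuous matrix $g=D\Phi\,a\,D\Phi^{\mathsf T}$ is uniformly positive definite, so $\Phi$ is a local diffeomorphism. It is proper because $\chi$ is bounded, and hence it is a diffeomorphism. It commutes with lattice translations, so it induces a diffeomorphism of the torus. This gives $\av{|\det D\Phi|}=1$.

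Under (A3) we have $g=bI$. Put $\beta:=(b/|\det D\Phi|)\circ\Phi^{-1}$. For compactly supported $\tau\in C^1$ and $\hat\tau:=\tau\circ\Phi^{-1}$, a change of variables gives
\[
\int\nabla\tau\cdot a\nabla v=\int\beta\,\nabla\hat\tau\cdot\nabla\hat v,\qquad\int b\,v^p\tau=\int\beta\,\hat v^p\hat\tau .
\]
Taking $v=\Phi_j$ in the first identity yields $\int\beta\,\partial_j\hat\tau=0$ for all $j$ and $\hat\tau$. So $\beta$ is constant, and the two equations are equivalent. The last statement now follows from \cite{GS}.
\end{proof}

\begin{lem}\label{L:GPflat}
Let $d\geq3$. If the medium $a=w^2I$, $b=w^{p_S+1}$ is flat, then $V$ is constant.
\end{lem}

\begin{proof}
We take determinants in $w^2D\Phi\,D\Phi^{\mathsf T}=bA/\av b$. Since $(b/w^2)^{d/2}=b$, we obtain
\[
|\det D\Phi|=b\,\av b^{-d/2}(\det A)^{1/2}.
\]
By Lemma \ref{L:flat} the mean of the left-hand side is $1$. Using $A\leq\av{w^2}I$, we get
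\[
\big\langle w^{\frac{2d}{d-2}}\big\rangle^{\frac{d-2}d}=(\det A)^{1/d}\leq\av{w^2}.
\]
By the equality case of H\"older's inequality, $w$ is constant. Then $V=E_*+\Delta w/w=E_*$.
\end{proof}

\subsection{Exponents Far from $p_S$}

\begin{lem}\label{L:serrin}
Let $d\geq3$ and let $p$ satisfy \eqref{range}. There is a continuous, positive and periodic function $b$ such that $-\Delta v=bv^p$ has a positive solution $v\in X$.
\end{lem}

\begin{proof}
The function $U$ solves this equation with the non-periodic coefficient $\beta_\infty:=U^{p_S-p}$. Let $\beta_L$ be the $L\Z^d$-periodic function which agrees with $\beta_\infty$ on $[-\frac L2,\frac L2]^d$. It is continuous, positive and bounded uniformly in $L$. On a small ball around $U$ in $X$ we define
\[
\mathcal F_L(v):=v-(-\Delta)^{-1}(\beta_Lv^p),\qquad L\in[1,\infty].
\]
Let $2s:=(d-2)p-d>0$. Then $|\beta_L-\beta_\infty|\rho^{-(d-2)p}\leq CL^{-s}\rho^{-d-s}$. By \eqref{conv}, $\mathcal F_L\to\mathcal F_\infty$ in $C^1$ on this ball as $L\to\infty$.

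We have $\mathcal F_\infty(U)=0$ and $\mathcal F_\infty'(U)=I-p(-\Delta)^{-1}U^{p_S-1}$. By Lemma \ref{L:green} with $a=I$, this operator is a compact perturbation of the identity, and its kernel lies in $\dot H^1$. Since $1<p<p_S$, the kernel is trivial by (N1). The implicit function theorem gives, for large $L$, a zero of $\mathcal F_L$ close to $U$ in $X$. Such a zero is positive.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} G. Allaire and R. Brizzi. A multiscale finite element method for numerical homogenization. \emph{Multiscale Model. Simul.} 4 (2005), 790--812.
\bibitem{BLR} A. Bahri, Y. Y. Li, and O. Rey. On a variational problem with lack of compactness: the topological effect of the critical points at infinity. \emph{Calc. Var. Partial Differential Equations} 3 (1995), 67--93.
\bibitem{BD} T. Bartsch and Y. Ding. On a nonlinear Schr\"odinger equation with periodic potential. \emph{Math. Ann.} 313 (1999), 15--37.
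\bibitem{BE} G. Bianchi and H. Egnell. A note on the Sobolev inequality. \emph{J. Funct. Anal.} 100 (1991), 18--24.
\bibitem{BDDT} W. Borrelli, E. Danesi, S. Dovetta, and L. Tentarelli. Dirac solitons in one-dimensional nonlinear Schr\"odinger equations. arXiv:2512.24089.
\bibitem{COV} C. Conca, R. Orive, and M. Vanninathan. On Burnett coefficients in periodic media. \emph{J. Math. Phys.} 47 (2006), 032902.
\bibitem{CV} C. Conca and M. Vanninathan. Homogenization of periodic structures via Bloch decomposition. \emph{SIAM J. Appl. Math.} 57 (1997), 1639--1659.
\bibitem{dPFM} M. del Pino, P. Felmer, and M. Musso. Two-bubble solutions in the super-critical Bahri-Coron's problem. \emph{Calc. Var. Partial Differential Equations} 16 (2003), 113--145.
\bibitem{DPS} T. Dohnal, D. Pelinovsky, and G. Schneider. Coupled-mode equations and gap solitons in a two-dimensional nonlinear elliptic problem with a separable periodic potential. \emph{J. Nonlinear Sci.} 19 (2009), 95--131.
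\bibitem{DR} T. Dohnal and G. Romani. Justification of the asymptotic coupled mode approximation of out-of-plane gap solitons in Maxwell equations. arXiv:2010.03473.
\bibitem{DU} T. Dohnal and H. Uecker. Coupled mode equations and gap solitons for the 2D Gross-Pitaevskii equation with a non-separable periodic potential. \emph{Phys. D} 238 (2009), 860--879.
\bibitem{GS} B. Gidas and J. Spruck. Global and local behavior of positive solutions of nonlinear elliptic equations. \emph{Comm. Pure Appl. Math.} 34 (1981), 525--598.
\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.
\bibitem{GHS} Q. Gu, X. Huang, and Y. Sun. Semi-linear elliptic inequalities on weighted graphs. \emph{Calc. Var. Partial Differential Equations} 62 (2023), Paper No. 42.
\bibitem{HL} B. Hua and R. Li. The existence of extremal functions for discrete Sobolev inequalities on lattice graphs. \emph{J. Differential Equations} 305 (2021), 224--241.
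\bibitem{IW} B. Ilan and M. I. Weinstein. Band-edge solitons, nonlinear Schr\"odinger/Gross-Pitaevskii equations, and effective media. \emph{Multiscale Model. Simul.} 8 (2010), 1055--1101.
\bibitem{KLS} V. Kondratiev, V. Liskevich, and Z. Sobol. Second-order semilinear elliptic inequalities in exterior domains. \emph{J. Differential Equations} 187 (2003), 429--455.
\bibitem{Kw} M. K. Kwong. Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$. \emph{Arch. Rational Mech. Anal.} 105 (1989), 243--266.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LSW} W. Littman, G. Stampacchia, and H. F. Weinberger. Regular points for elliptic equations with discontinuous coefficients. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963), 43--77.
\bibitem{Me} J. Mederski. Solutions to a nonlinear Schr\"odinger equation with periodic potential and zero on the boundary of the spectrum. \emph{Topol. Methods Nonlinear Anal.} 46 (2015), 755--771.
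\bibitem{OZ} H. Owhadi and L. Zhang. Metric-based upscaling. \emph{Comm. Pure Appl. Math.} 60 (2007), 675--723.
\bibitem{Pa} A. Pankov. Periodic nonlinear Schr\"odinger equation with application to photonic crystals. \emph{Milan J. Math.} 73 (2005), 259--287.
\bibitem{Re} O. Rey. The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent. \emph{J. Funct. Anal.} 89 (1990), 1--52.
\bibitem{We} M. I. Weinstein. Modulational stability of ground states of nonlinear Schr\"odinger equations. \emph{SIAM J. Math. Anal.} 16 (1985), 472--491.
\bibitem{WZ} M. Willem and W. Zou. On a Schr\"odinger equation with periodic potential and spectrum point zero. \emph{Indiana Univ. Math. J.} 52 (2003), 109--132.
\end{thebibliography}

\end{document}
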